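\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\x}{\times}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\indic}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Inverse scattering on asymptotically symmetric spaces]{Scattering and Inverse Scattering on Asymptotically Symmetric Spaces of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

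\begin{abstract}
We show that a complete Riemannian manifold which is asymptotic, at some exponential rate, to a symmetric space of noncompact type is determined by its scattering operator on any set of energies of positive measure. The rank is arbitrary, and neither the topology nor the metric on the end is assumed known. This follows from a theorem for manifolds with convex ends, which uses no compactification and also covers the asymptotically real and complex hyperbolic cases. The main step is a support theorem for the wave equation which remains valid in the presence of flats.
\end{abstract}
\maketitle

\section{Introduction}

The inverse scattering problem asks whether a complete manifold can be recovered from the way it scatters waves coming from infinity. For asymptotically hyperbolic manifolds, Joshi and S\'a Barreto \cite{JSB} recovered the Taylor series of the metric at infinity from one energy, and S\'a Barreto \cite{SA} recovered the whole manifold from all energies, see also \cite{HSB}. Guillarmou and S\'a Barreto \cite{GSB} extended the latter result to the asymptotically complex hyperbolic (ACH) manifolds of Epstein, Melrose and Mendoza \cite{EMM}. In these theorems the metric is unknown all the way to infinity. Once an end is known, as in the work of Isozaki and Lassas \cite{IL}, the question becomes one about measurements at finite distance. On compact manifolds that question was answered by Belishev and Kurylev \cite{BK} using all frequencies, and in dimension at least three in the recent preprint \cite{OA} at frequency zero.

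Both hyperbolic spaces have rank one. For symmetric spaces of higher rank, such as $SL(n,\rr)/SO(n)$ with $n\geq3$ or the bounded symmetric domains other than the ball, the direct theory has been studied in \cite{STS,MV,ST,KA}, and it resembles the quantum many body problem. We know of no inverse result with an unknown end in this setting. The aim of this paper is to prove one, for all symmetric spaces of noncompact type.

We first recall how the argument goes in rank one. Let $r$ be the distance to a large compact set. Waves have a radiation field on the boundary of a compactification, and a support theorem says that a wave with no radiation in the cone $\{r>|t|+a\}$ has initial data supported in $\{r\leq a\}$. Boundary control then gives the metric. The support theorem rests on the fact that the principal curvatures of the spheres $\{r=a\}$ are bounded away from zero. In higher rank they are equal to $1/r$ along a flat. A geodesic of the flat which is tangent to a large sphere at time $0$ leaves the cone in both time directions, so the radiation does not see it. The same difficulty is present in Helgason's support theorem for the Euclidean Radon transform \cite{HE1}. Its extension to radiation fields in \cite{SA2} separates variables, which is impossible for a general perturbation.

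Let $(X_0,g_0)$ be a symmetric space of noncompact type, $r$ the distance to a point $o$, and $E_0$ the bottom of the spectrum of $\Delta_{g_0}\geq0$. We say that a complete connected manifold $(X,g)$ is \emph{asymptotic to $X_0$} if, outside a relatively compact open set, $X$ is identified with $\{r\geq r_0\}\subset X_0$, and there is $\eps>0$ such that
\begin{equation}\label{asym}
|\mc L_{Z_1}\cdots\mc L_{Z_k}(g-g_0)|_{g_0}=O(e^{-\eps r})
\end{equation}
for all $k\geq0$ and all Killing fields $Z_1,\dots,Z_k$ of $g_0$. This is the analogue of a conormal perturbation in rank one, and $\eps$ may be as small as one likes. Let $\mc J:L^2(X_0)\to L^2(X)$ be the identification of half-densities on the end, multiplied by a cutoff equal to $1$ near infinity. We will see that the wave operators
\[W_\pm(X,X_0)=\lim_{t\to\pm\infty}e^{it\Delta_g}\mc Je^{-it\Delta_{g_0}}\]
exist as strong limits and are complete. The scattering operator $S=W_+^*W_-$ is then unitary on $L^2(X_0)$ and commutes with $\Delta_{g_0}$. Our main result is

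\begin{theo}\label{main}
Let $X_0$ be a symmetric space of noncompact type, of any rank. Let $(X_1,g_1)$ and $(X_2,g_2)$ be asymptotic to $X_0$, with scattering operators $S_1$ and $S_2$. If
\[S_1\indic_I(\Delta_{g_0})=S_2\indic_I(\Delta_{g_0})\]
for a Borel set $I\subset(E_0,\infty)$ of positive measure, then there is a diffeomorphism $\Phi:X_1\to X_2$ with $\Phi^*g_2=g_1$. On the end, $d_{g_0}(\Phi(x),x)=O(e^{-\eps'r})$ for some $\eps'>0$.
\end{theo}

The proof uses little of the symmetry of $X_0$. In Section \ref{ends} we introduce \emph{admissible} manifolds. They have an end with a product decomposition $g=dr^2+h(r)$ which is at least as convex as a cone, and a single threshold $E_0$. Symmetric spaces of noncompact type are admissible, and so are all asymptotically hyperbolic and ACH manifolds. We call two metrics $g_j=dr^2+h_j(r)$ on the same end \emph{exponentially close} if, for some $\eps>0$, all covariant derivatives of $g_1-g_2$ are $O(e^{-\eps r})$.

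\begin{theo}\label{general}
Let $(X_1,g_1)$ be admissible, and let $(X_2,g_2)$ be a complete connected manifold with the same end and an exponentially close metric. Suppose that $W_+(X_2,X_1)=W_-(X_2,X_1)$ on the range of $\indic_I(\Delta_{g_1})$, where $I\subset(E_0,\infty)$ has positive measure. Then there is an isometry from $X_1$ to $X_2$ which is the identity near infinity.
\end{theo}

This contains the inverse theorem of \cite{GSB}, once the structure on the boundary has been read off from the principal symbol as is done there. It also allows perturbations of ACH metrics which decay like any positive power of the boundary defining function and have no expansion. The key step is

\begin{theo}\label{support}
Let $(X,g)$ be admissible. There is $a_0$ with the following property. Let $a\geq a_0$, and let $u$ be a smooth function on $\mc C_a=\{r>|t|+a\}\subset\rr\x X$ which is even in $t$ and satisfies
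\[(\pl_t^2+\Delta_g-E_0)u=0,\qquad e^{\delta r}\big(|\pl_t^ju|+|\nabla\pl_t^ju|\big)\in L^2(\mc C_a),\]
for some $\delta>0$ and all $j\geq0$. Then $u(0,\cdot)=0$ in $\{r>a\}$.
\end{theo}

Our estimates come from the scaling multiplier with weights depending on $r^2-t^2$. This is the method of Alexakis and Shao \cite{AS}, see also \cite{ASS}, and we truncate the weights in the manner of Froese and Herbst \cite{FH}. Alexakis and Shao work outside a full light cone of Minkowski space, and they observed that a negative squared mass gives a term of good sign. Our cone has a compact set at its vertex about which nothing is known. To deal with it, we transmute $u$ into a Klein--Gordon wave of squared mass $-\kappa^2$ and let $\kappa\to\infty$. No local uniqueness theorem for waves is used. The passage from the support theorem to the metric follows the plan of \cite{SA,GSB}. We do not treat a single energy, or metrics whose difference decays only polynomially.

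The paper is organized as follows. Section \ref{model} deals with the symmetric space itself and Section \ref{ends} with admissible manifolds. We prove the Carleman estimates in Section \ref{carl} and construct the scattering operator in Section \ref{scat}. Section \ref{supp} contains the support theorem and Section \ref{inv} the inverse problem. In the appendix we put the metrics \eqref{asym} in product form.

\section{The model case of $G/K$}\label{model}

We write $X_0=G/K$, where $G$ is the identity component of the isometry group, and we view $\mf g=\mf k\oplus\mf p$ as the space of Killing fields. Let $\mf a\subset\mf p$ be a Cartan subspace, of dimension $\ell$. The positive roots $\alpha$ have multiplicities $m_\alpha$, and $E_0=|\varrho|^2$ with $\varrho=\frac12\sum m_\alpha\alpha$. We denote by $H(\gamma)\in\overline{\mf a^+}$ the Cartan projection of $\gamma\in G$, and by $\mc L^I$ a product of $|I|$ Lie derivatives along elements of a fixed basis of $\mf g$. Our reference for harmonic analysis on $X_0$ is \cite{HE2}.

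\subsection{The distance function}

\begin{lem}\label{dist}
In $\{r\geq1\}$, $\nabla^2r$ is bounded, $\nabla^2r^2\geq2g_0$, and $|\nabla Zr|\leq C/r$ for $Z\in\mf g$. Each $\nabla^j\mc L^Ir$ is polynomially bounded in $r$.
\end{lem}
\begin{proof}
The eigenvalues of $\frac12\nabla^2r^2$ at $\exp(H)o$ are $1$ and $\alpha(H)\coth\alpha(H)$. Up to sign, $Zr(x)=\cjg Z(o),\exp_o^{-1}x\cjd/r$, and $\exp_o^{-1}$ is $1$-Lipschitz. This proves the first three claims.

For the last one it suffices to bound the derivatives of $d(x',x)^2$ in both variables, for $x'$ near $o$, on each irreducible factor. Such a factor is totally geodesic in a space of positive matrices, and there $d(A,B)^2$ is a multiple of $\operatorname{tr}\log^2(A^{-1}B)$. Take normal coordinates $A=e^{Y'}$ and $B=B_0^{1/2}e^YB_0^{1/2}$, and let $Y,Y'$ be small and complex. Every eigenvalue of $A^{-1}B$ has the form $\cjg B\xi,\xi\cjd/\cjg A\xi,\xi\cjd$. It therefore lies in the right half-plane, and its logarithm is $O(1+r(B_0))$. Cauchy's inequalities finish the proof.
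\end{proof}

We will need functions $\psi$ whose covariant derivatives are polynomially bounded and which satisfy, for large $r$,
\begin{equation}\label{psi}
\begin{gathered}
\psi=r^2+O(r),\qquad|\nabla\psi|^2=4\psi+O(1),\\
2g\leq\nabla^2\psi\leq Crg,\qquad\Delta_g^2\psi\leq8E_0+\beta,
\end{gathered}
\end{equation}
with $\beta$ small. The function $r^2$ can fail the last condition near the walls of the Weyl chamber, so we average it over the center.

\begin{lem}\label{average}
On $X_0$ the function $\Delta_{g_0}^2r^2$ is bounded, and for every $\beta>0$ there is a function $\psi$ satisfying \eqref{psi}.
\end{lem}
\begin{proof}
We have $-\Delta_{g_0}r^2=2\ell+2\Theta$, where $\Theta(H)=\sum m_\alpha\alpha(H)\coth\alpha(H)$. Hence
\[\Delta_{g_0}^2r^2=2\Big(\sum_i\pl_i^2+\sum_\alpha m_\alpha\coth\alpha(H)\,\pl_\alpha\Big)\Theta,\]
where the $\pl_i$ are orthonormal in $\mf a$ and $\pl_\alpha$ is the derivative along $\alpha$. The first and second derivatives of $\Theta$ are bounded, and $\pl_\alpha\Theta=0$ on $\ker\alpha$ by Weyl invariance. So $\Delta_{g_0}^2r^2$ is bounded. As $\min_\alpha\alpha(H)\to\infty$, the gradient of $\Theta$ tends to $2\varrho$ and its Hessian to $0$, so $\Delta_{g_0}^2r^2\to8E_0$.

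Fix $H_0\in\mf a^+$ and set
\[\psi(x)=\int_Kd(x,z_k)^2\,dk,\qquad z_k=k\exp(TH_0)o.\]
The bounds on $\psi$ and $\nabla^2\psi$, and the polynomial bounds, follow from Lemma \ref{dist}. The quantity $\psi-\frac14|\nabla\psi|^2$ is the variance of $k\mapsto\exp_x^{-1}z_k$. It is bounded since $\exp_x^{-1}$ is $1$-Lipschitz.

To estimate $\Delta_{g_0}^2\psi$ we use the almost additivity of the Cartan projection, as in \cite{BE}. For $\eta>0$ there is a set $K_\eta\subset K$ of measure at least $1-\eta$ such that
\begin{equation}\label{cartan}
|H(a'ka)-H(a')-H(a)|\leq C_\eta,\qquad k\in K_\eta,\quad a,a'\in\exp\overline{\mf a^+}.
\end{equation}
Indeed, let $\pi$ be an irreducible finite dimensional representation with highest restricted weight $\omega$, and $e$ a unit vector of that weight. With the usual inner product, $\|\pi(\gamma)\|=e^{\omega(H(\gamma))}$, and so
\[|\cjg\pi(k)e,e\cjd|\leq e^{\omega(H(a'ka)-H(a')-H(a))}\leq1.\]
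The left side is the modulus of a nonzero analytic function on the connected group $K$, so it is small only on a set of small measure. Finitely many such $\omega$ span $\mf a^*$, and \eqref{cartan} follows. Thus for every $x$, and all $k$ outside a set of measure $\eta$, the vector valued distance from $x$ to $z_k$ is at least $cT-C_\eta$ away from the walls. Taking $\eta$ small and then $T$ large gives $|\Delta_{g_0}^2\psi-8E_0|\leq\beta$.
\end{proof}

\subsection{The resolvent}

We write $\mc E(v)=\int|\nabla v|^2-E_0|v|^2$.

\begin{lem}\label{res0}
Let $\eta>0$. The operator $e^{-\eta r}(\Delta_{g_0}-z)^{-1}e^{-\eta r}$ on $L^2(X_0)$ continues holomorphically from $\{\im z>0\}$ across $(E_0,\infty)$. Moreover
\[\int e^{-2\eta r}(|\nabla v|^2+|v|^2)\leq C\mc E(v),\qquad v\in C_0^\infty(X_0).\]
\end{lem}
\begin{proof}
Let $\mc P_\la$ be the Poisson transform, acting on $L^2$ of the Furstenberg boundary. The Plancherel formula reads
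\[F(\Delta_{g_0})=C\int_{\mf a^*}F(E_0+|\la|^2)\,\mc P_\la\,{}^t\mc P_{-\la}\,|\mathbf c(\la)|^{-2}d\la,\]
and $|\mathbf c(\la)|^{-2}$ is real analytic and $O(|\la|^2)$ at $0$. On the $K$-orbit of $\exp(H)o$, $\mc P_\la$ is a convolution on $K$. The $L^1$ norm of its kernel is a spherical function, bounded by $C(1+r)^de^{|\im\la|r-\varrho(H)}$. The volume density is $O(e^{2\varrho(H)})$, so $e^{-\eta r}\mc P_\la$ is bounded into $L^2(X_0)$ and holomorphic for $|\im\la|<\eta$. In polar coordinates on $\mf a^*$ we see that the weighted spectral density is analytic on $(E_0,\infty)$. A contour deformation gives the continuation.

Write $v=v_0+v_1$ with $v_0=\indic_{[E_0,E_0+1]}(\Delta_{g_0})v$. Then $\|v_1\|_{H^1}^2\leq C\mc E(v)$. Since $|\la|^{-2}|\mathbf c(\la)|^{-2}$ is integrable near $0$, the Cauchy--Schwarz inequality bounds $\|e^{-\eta r}v_0\|^2$ and $\|e^{-\eta r}\Delta_{g_0}v_0\|^2$ by $C\mc E(v)$. An integration by parts does the same for $\|e^{-\eta r}\nabla v_0\|^2$.
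\end{proof}

\section{Manifolds with convex ends}\label{ends}

\subsection{Admissible manifolds}

Let $(X,g)$ be complete and connected, of dimension at least two. A \emph{product decomposition} identifies the complement of a relatively compact open set with $[r_0,\infty)\x M$, where $M$ is closed and $r_0>1$, so that $g=dr^2+h(r)$. We extend $r$ smoothly to the rest of $X$, with values in $[1,r_0)$.

\begin{defn}
A manifold with a product decomposition is \emph{admissible}, with threshold $E_0\geq0$, if the following hold.

{\rm(H1)} The Ricci curvature and $\nabla^2r$ are bounded, and all covariant derivatives of $r$ are polynomially bounded. For large $r$, $\Delta_g^2r=O(1/r)$ and $\nabla^2r\geq h/(r+c)$ for some constant $c$.

{\rm(H2)} For each $\beta>0$ there is a function $\psi$ as in \eqref{psi}.

{\rm(H3)} For each $\eta>0$ there is $C$ such that $\int e^{-\eta r}(|\nabla v|^2+|v|^2)\leq C\mc E(v)$ for all $v\in C_0^\infty(\{r>C\})$.

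{\rm(H4)} For each $\eta>0$, $e^{-\eta r}(\Delta_g-z)^{-1}e^{-\eta r}$ continues meromorphically from $\{\im z>0\}$ across $(E_0,\infty)$, as a bounded operator on $L^2(X)$.
\end{defn}

After adding a constant to $r$ we may assume that $\nabla^2r^2\geq2g$ for large $r$. Let $\mu=-\Delta_gr$ be the mean curvature. Both $\mu$ and $\pl_r\mu=-|\nabla^2r|^2-\mathrm{Ric}(\pl_r,\pl_r)$ are bounded, and
\begin{equation}\label{bilap}
\Delta_g^2F(r)=F'\Delta_g^2r+(\mu^2+2\pl_r\mu)F''+2\mu F'''+F''''.
\end{equation}
So the bound on $\Delta_g^2r$ in (H1) means that $\Delta_g^2r^2$ is bounded. By Section \ref{model}, $X_0$ in polar coordinates is admissible. Note also that Bochner's formula gives $\|v\|_{H^2}\leq C(\|\Delta_gv\|+\|v\|)$, with or without weights $e^{\eta r}$.

\subsection{ACH manifolds}

Let $X$ be an ACH manifold of dimension $2n+2$, with the product decomposition of \cite[Section 3]{GSB}, and set $r=-2\log\rho$. The principal curvatures of the level sets of $r$ tend to $\frac12$ and $1$, and $\mu=n+1+O(e^{-r/2})$ with all derivatives. Thus (H1) holds, and by \eqref{bilap} so does (H2), with $\psi=r^2$ and $E_0=(n+1)^2/4$.

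On half-densities the radial part of $\mc E(v)$ is $\int|\pl_rv|^2+O(e^{-r/2})|v|^2$, so (H3) follows from Hardy's inequality on a half-line. By \cite{EMM}, the resolvent at $z=\la(n+1-\la)$ is meromorphic near $\operatorname{Re}\la=\frac{n+1}2$ as an element of $\Psi_\Theta^{-2,2\la,2\la}$. After multiplication by $\rho^{2\eta}$ on both sides, its kernel vanishes to order greater than $n+1$ at both side faces, and Schur's test gives (H4). Asymptotically hyperbolic manifolds are treated in the same way, using \cite{MM}.

\subsection{Perturbations}

\begin{lem}\label{stable}
Let $g=dr^2+h(r)$ be exponentially close to an admissible metric $g'$ on the same end. Then $g$ satisfies {\rm(H1)}, {\rm(H2)} and {\rm(H3)}, with the same threshold.
\end{lem}
\begin{proof}
The polynomial bounds show that passing from $g'$ to $g$ changes all the expressions in (H1) and \eqref{psi} by exponentially small terms. This gives (H1), with $c+1$ in place of $c$. The form $\mc E$ changes by $O(\int e^{-\eps r}(|\nabla v|^2+|v|^2))$, which gives (H3).

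If $\psi$ satisfies \eqref{psi} for $g'$, we use $\tilde\psi=\psi+r+1/r$ for $g$. We have $\nabla^2(r+1/r)\geq r^{-3}g$ for large $r$, and this restores $\nabla^2\tilde\psi\geq2g$. By \eqref{bilap}, $\Delta_g^2(r+1/r)\to0$. Finally $\psi-r^2$ is convex in $r$ and $O(r)$, so $\pl_r\psi=2r+O(1)$. Hence $|\nabla\tilde\psi|^2=4\tilde\psi+O(1)$.
\end{proof}

We will see in Proposition \ref{stable2} that (H4) is preserved too.

\section{Carleman Estimates}\label{carl}

In this section and in Section \ref{supp} we use only (H1) and (H2), and all functions may be taken real. On $\rr\x X$ let $\bg=-dt^2+g$, with gradient $\bD$, and
\[\Box=-\pl_t^2-\Delta_g,\qquad L=\Box+E_0,\qquad|\pl v|^2=v_t^2+|\nabla v|^2.\]
Given a function $\psi$ on $X$, $\gamma\in\{0,1\}$ and $c\in[1,2]$, we set
\begin{gather*}
\varphi=\psi-\gamma t^2,\qquad Y=\bD\varphi=\nabla\psi+2\gamma t\pl_t,\qquad N=\bg(Y,Y),\\
b=\tfrac12\Box\varphi-c,\qquad\mc Av=Yv+bv.
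\end{gather*}
For functions $v$ and $V$, consider the current
\begin{equation}\label{current}
\bj=(\mc Av)\bD v-\tfrac12\big(\bg(\bD v,\bD v)-Vv^2\big)Y-\tfrac12v^2\bD b.
\end{equation}
Expanding each term, and using $\Box b=\frac12\Delta_g^2\psi$, we get
\begin{equation}\label{div}
\begin{split}
\dv\bj={}&(\Box v+Vv)\mc Av+(\nabla^2\psi-cg)(\nabla v,\nabla v)+(c-2\gamma)v_t^2\\
&+\big(cV+\tfrac12YV-\tfrac14\Delta_g^2\psi\big)v^2.
\end{split}
\end{equation}
If $v=e^{F(\varphi)}u$, then
\begin{equation}\label{conj}
e^FLu=Lv+qv-2F'\mc Av,\qquad q=N(F'^2-F'')-2cF'.
\end{equation}

\begin{lem}\label{basic}
Let $\psi$ satisfy \eqref{psi} and put $s=\sqrt\varphi$. Let $k:[1,\infty)\to[0,\kappa]$ be smooth and non-increasing, with $|sk'|+|s^2k''|\leq\eta\leq1$, and let $F(\varphi)=\int_1^sk$. There is $C$, depending only on $\psi$ and $\kappa$, such that
\begin{multline*}
\int\frac ks(\mc Av)^2+(2-c)|\nabla v|^2+(c-2\gamma)v_t^2\\
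+\Big(k^2-(2-c)E_0-\beta-2\kappa\eta-\frac Cs\Big)v^2\leq\int|e^FLu|\,|\mc Av|
\end{multline*}
for $v=e^Fu$ and $u\in C_0^\infty(\{\varphi>C\})$. If $\gamma=0$, $u$ may instead be periodic in $t$, the integrals being taken over a period.
\end{lem}
\begin{proof}
We have $N=4s^2+O(1)$ and
\[F'=\frac k{2s},\qquad F''=\frac{sk'-k}{4s^3}\leq0,\qquad F'''=O(s^{-5}).\]
Thus $q=k^2+O(1/s)$. Since $\nabla^2\psi\geq2g$, we have $YN=2\bD^2\varphi(Y,Y)\geq4N$ for both values of $\gamma$. Using $Y\varphi=N$ and $F'^2-F''\geq0$, we find
\[Yq\geq4NF'^2+2N^2F'F''-\frac Cs\geq4skk'-\frac Cs\geq-4\kappa\eta-\frac Cs.\]
Now integrate \eqref{div} with $V=E_0+q$. By \eqref{conj}, $\Box v+Vv=e^FLu+(k/s)\mc Av$, and the last bound in \eqref{psi} gives the result.
\end{proof}

We fix a non-increasing cutoff $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $0\leq k_0\leq\kappa$ we will use the truncated weights given by
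\begin{equation}\label{trunc}
k(s)=k_0+(\kappa-k_0)\chi(\log s/\log T).
\end{equation}
For these $\eta=O(1/\log T)$ and $F\leq k_0s+C_T$. As $T\to\infty$, $F$ increases to $\kappa(s-1)$.

\begin{lem}\label{stat}
Let $\delta>0$. For $w\in H^2(X)$ and $E$ in a compact subset of $(E_0,\infty)$,
\[\|e^{\delta r}w\|_{H^1}\leq C\big(\|re^{\delta r}(\Delta_g-E)w\|+\|w\|_{H^1}\big).\]
In particular the left side is finite if the right side is.
\end{lem}
\begin{proof}
Let $\omega^2=E-E_0$. We apply Lemma \ref{basic} to $u=\cos(\omega t)w$, with $\gamma=0$ and the weight \eqref{trunc} for $k_0=0$, $\kappa=\delta$. Over a period, $\int v_t^2=\omega^2\int v^2$. Choose $c<2$, $\beta$, $T$ and the support of $w$ so that $(2-c)E_0+\beta+2\kappa\eta+C/s\leq\omega^2/2$. Since $|\mc Av|\leq Cr(|v|+|\nabla v|)$, we obtain
\[\|e^Fw\|_{H^1}\leq C\|re^F(\Delta_g-E)w\|\]
for $w$ with compact support in $\{r>r_1\}$. Here $C$ and $r_1$ are independent of $T$. The weight $F$ is bounded, and $\|r[\Delta_g,\chi(r/R)]w\|\to0$ as $R\to\infty$ for $w\in H^1$. So the support need not be compact. Apply this to $(1-\chi(r/r_1))w$, let $T\to\infty$, and recall that $s=r+O(1)$.
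\end{proof}

The next estimate is uniform down to the threshold. We put $\theta=(r^2+t^2)^{-1/2}$.

\begin{lem}\label{unif}
Let $\delta>0$. There are $C$ and $r_1$ such that
\[\big\|\theta e^{\delta r}(|u|+|\pl u|)\big\|\leq C\|\theta re^{\delta r}Lu\|+C\big\|\theta(|u|+|\pl u|)\big\|_{L^2(r<r_1)}\]
whenever $u$ is smooth and $e^{\delta'r}(|u|+|\pl u|+|Lu|)\in L^2(\rr\x X)$ for some $\delta'>\delta$.
\end{lem}
\begin{proof}
Take $\gamma=0$, $k\equiv\delta$, and $c<2$ and $\beta$ with $(2-c)E_0+\beta\leq\delta^2/2$. The right side in Lemma \ref{basic} can be absorbed by the first term on the left. This gives
\[\|e^{\delta r}(|u|+|\pl u|)\|\leq C\|r^{1/2}e^{\delta r}Lu\|\]
for $u$ with compact support in a region where $r$ is large. Under our decay assumption, cutoffs in $r$ and $t$ remove the compactness. Apply this to $(1-\chi(2r/r_1))\theta u$. We have $|[L,\theta]u|\leq Cr^{-1}\theta(|u|+|\pl u|)$, so this commutator is absorbed when $r_1$ is large.
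\end{proof}

\section{The Resolvent and the Scattering Operator}\label{scat}

\subsection{The resolvent}

We write $R(z)=(\Delta_g-z)^{-1}$. The next proof uses Theorem \ref{support}, whose proof does not depend on this section.

\begin{prop}\label{spec}
Let $(X,g)$ be admissible. The spectral projector $\Pi=\indic_{[0,E_0]}(\Delta_g)$ has finite rank. On $\mc H=\ker\Pi$ the spectrum is absolutely continuous. For every $\eta>0$, the spectral density
\[D(E)=\frac1{2\pi i}\big(R(E+i0)-R(E-i0)\big):e^{-\eta r}L^2\to e^{\eta r}H^2\]
is real analytic on $(E_0,\infty)$.
\end{prop}
\begin{proof}
By (H3) and a quadratic partition of unity,
\[\int e^{-r}(|\nabla v|^2+|v|^2)\leq C\mc E(v)+C\int_{r\leq C}|v|^2,\qquad v\in H^1(X).\]
On the range of $\Pi$ we have $\mc E\leq0$, so this range is finite dimensional by Rellich's theorem.

A pole of the continuation (H4) at a real $E>E_0$ is simple, because $\|R(z)\|\leq1/\im z$. Its residue is then given by the projector on $\ker(\Delta_g-E)$. An element $w$ of this kernel decays exponentially by Lemma \ref{stat}. Theorem \ref{support}, applied to $\cos(t\sqrt{E-E_0})w$, shows that $w=0$ near infinity, and $w=0$ by elliptic unique continuation. So there are no such poles. Taking adjoints gives the continuation from below, and the rest follows from Stone's formula and the weighted $H^2$ estimate.
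\end{proof}

Let $(X_1,g_1)$ and $(X_2,g_2)$ have exponentially close metrics on the same end. We use the index $j$ for the objects attached to $X_j$. Let $\mc J:L^2(X_1)\to L^2(X_2)$ be the identification of half-densities, multiplied by a cutoff equal to $1$ near infinity. Then
\[B=\Delta_2\mc J-\mc J\Delta_1\]
is a second order operator on the end, with coefficients $O(e^{-\eps r})$.

\begin{prop}\label{stable2}
If $X_1$ is admissible, so is $X_2$.
\end{prop}
\begin{proof}
By Lemma \ref{stable} only (H4) remains, and we may suppose $2\eta<\eps$. If $\im z_0$ is large, $R_2(z_0)$ maps $e^{-\eta r}L^2$ to $e^{-\eta r}H^2$. Set
\[Q(z)=R_2(z_0)+(z-z_0)\mc JR_1(z)\mc J^*R_2(z_0).\]
Then $(\Delta_2-z)Q(z)=1+\mc K(z)$, where
\[\mc K(z)=(z-z_0)\big(\mc J\mc J^*-1+BR_1(z)\mc J^*\big)R_2(z_0).\]
By Proposition \ref{spec} for $X_1$, $\mc K(z)$ is holomorphic on $e^{-\eta r}L^2$ across $(E_0,\infty)$. It is compact. Indeed $\mc J\mc J^*-1$ has compact support, $R_1(z)\mc J^*R_2(z_0)$ maps into $e^{\eta r}H^2\cap H^4_{\rm loc}$, and $B$ decays faster than $e^{-2\eta r}$. Since $\mc K(z_0)=0$, the analytic Fredholm theorem continues $R_2(z)=Q(z)(1+\mc K(z))^{-1}$.
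\end{proof}

\subsection{The wave operators}

From now on $X_1$ and $X_2$ are admissible. Let $\mc D_1$ be the set of functions $f=\zeta(\Delta_1)f_0$ with $f_0\in C_0^\infty(X_1)$ and $\zeta\in C_0^\infty(E_0,\infty)$. It is dense in $\mc H_1\cap H^2$. For such $f$, Proposition \ref{spec} gives
\begin{equation}\label{decay}
e^{-it\Delta_1}f=\int e^{-itE}\zeta(E)D_1(E)f_0\,dE=O(|t|^{-\infty})\quad\text{in }e^{\eta r}H^2.
\end{equation}
Hence $Be^{-it\Delta_1}f=O(|t|^{-\infty})$ in $L^2$. By Cook's method,
\[W_\pm=W_\pm(X_2,X_1)=\lim_{t\to\pm\infty}e^{it\Delta_2}\mc Je^{-it\Delta_1}\]
exist on $\mc H_1$. They are isometric, intertwine the Laplacians and satisfy the chain rule. The same is true with $X_1$ and $X_2$ exchanged, so $W_\pm:\mc H_1\to\mc H_2$ are unitary.

\begin{lem}\label{allE}
If $W_+=W_-$ on the range of $\indic_I(\Delta_1)$, with $I\subset(E_0,\infty)$ of positive measure, then $W_+=W_-$.
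\end{lem}
\begin{proof}
For $f_0,f_0'\in C_0^\infty$, Cook's formula and Parseval's identity give
\begin{equation}\label{density}
\cjg(W_+-W_-)\zeta(\Delta_1)f_0,f_0'\cjd=2\pi i\int\zeta(E)\cjg BD_1(E)f_0,D_2(E)f_0'\cjd\,dE.
\end{equation}
The density on the right is analytic and vanishes almost everywhere on $I$.
\end{proof}

Suppose now that $W_+=W_-=U$, and extend $U$ by zero on the range of $\Pi_1$. Let $P_j=\Delta_j-E_0$. For $f\in\mc H_1$ we compare the two waves by setting
\[w_f(t)=e^{-it\sqrt{P_2}}Uf-\mc Je^{-it\sqrt{P_1}}f.\]

\begin{prop}\label{close}
Let $0<\delta<\eps$. Then for all $f\in\mc H_1\cap H^2$,
\[\big\|\theta e^{\delta r}(|w_f|+|\pl w_f|)\big\|_{L^2(\rr\x X_2)}\leq C\|(1+\Delta_1)f\|.\]
\end{prop}
\begin{proof}
By density and Fatou's lemma we may assume $f=\zeta(\Delta_1)f_0\in\mc D_1$. Since $U$ is equal to both wave operators, \eqref{decay} shows that $e^{-it\Delta_2}Uf-\mc Je^{-it\Delta_1}f$ is $O(|t|^{-\infty})$ in $L^2$ as $t\to+\infty$ and as $t\to-\infty$. So it can be written as $\int e^{-itE}\hat w(E)dE$, with $\hat w$ continuous in $L^2(X_2)$ and supported in $\operatorname{supp}\zeta$. Moreover
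\[(\Delta_2-E)\hat w(E)=-\zeta(E)BD_1(E)f_0.\]
By Lemma \ref{stat}, $e^{\delta'r}\hat w(E)$ is bounded in $H^1$ for every $\delta'<\eps$. We have
\[w_f(t)=\int e^{-it\sqrt{E-E_0}}\hat w(E)\,dE,\qquad Lw_f=Be^{-it\sqrt{P_1}}f.\]
Plancherel's theorem in $t$ then shows that Lemma \ref{unif} applies to $w_f$. Uniformly in $t$, the $L^2(X_2)$ norms of $re^{\delta r}Lw_f$, $w_f$ and $\pl w_f$ are at most $C\|(1+\Delta_1)f\|$. As $\theta\leq(1+t^2)^{-1/2}$, the result follows.
\end{proof}

\section{The Support Theorem}\label{supp}

In this section we prove Theorem \ref{support}. Choose $a_0\geq r_0$ such that $\nabla^2r^2\geq2g$ for $r\geq a_0$. Let $u$ be as in the theorem, let $a'>a$, and put $\sigma=\sqrt{r^2-t^2}$. Note that $\sigma^2\geq ar$ on $\mc C_a$. The proof consists of two lemmas.

\begin{lem}\label{sup1}
For every $\kappa>0$, $e^{\kappa\sigma}(|u|+|\pl u|)\in L^2(\mc C_{a'})$.
\end{lem}
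\begin{lem}\label{sup2}
The conclusion of Lemma \ref{sup1} implies that $u(0,\cdot)=0$ in $\{r>a'\}$.
\end{lem}

Since $a'>a$ is arbitrary, the theorem follows from them.

\begin{proof}[Proof of Lemma \ref{sup1}]
Let $k_0=\delta/2$ and $\kappa>k_0$. We use Lemma \ref{basic} with $\gamma=1$, $c=2$, $\beta=k_0^2/4$ and the weight \eqref{trunc}. Let $\zeta=\zeta_0(r-t-A)\zeta_0(r+t-A)$, where $\zeta_0=0$ on $(-\infty,0]$ and $\zeta_0=1$ on $[1,\infty)$. On the support of $\zeta$ we have $\sigma^2\geq Ar$ and $s^2=\sigma^2+O(r)$. So if $A$ and $T$ are large, $\sigma\leq2s$ there and the coefficient of $v^2$ in Lemma \ref{basic} is at least $k_0^2/2$. Absorbing $\mc Av$ by the first term, we obtain
\begin{equation}\label{hyp}
\|e^F\zeta u\|\leq C\|s^{1/2}e^FL(\zeta u)\|,
\end{equation}
with $C$ independent of $T$. To justify this we first multiply $\zeta u$ by $\chi(r/R)$. The error tends to zero as $R\to\infty$, because $e^F\leq C_Te^{\delta r/2}$.

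The function $L(\zeta u)$ is $O(|u|+|\pl u|)$ and is supported in $A\leq r-|t|\leq A+1$. There $F\leq\kappa s\leq C\sqrt r$, so the right side of \eqref{hyp} is bounded as $T\to\infty$. Hence $e^{\kappa\sigma/2}\zeta u\in L^2$. On the part of $\mc C_a$ where $\zeta\neq1$ we have $\sigma\leq C\sqrt r$. As $\kappa$ is arbitrary, $e^{\kappa\sigma}u\in L^2(\mc C_a)$ for all $\kappa$.

Finally let $\zeta$ be a similar cutoff, equal to $1$ on $\mc C_{a'}$ and supported in $\mc C_a$. Integrating by parts and using $\Delta_gu=E_0u-u_{tt}$, we get
\[\int\zeta^2e^{2\kappa\sigma}|\pl u|^2\leq C\int_{\mc C_a}re^{2\kappa\sigma}|u|\,(|u|+|\pl u|+|u_{tt}|)<\infty.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{sup2}]
For $\kappa>0$ and $0\leq\tau\leq r(x)-a'$, define
\[u_\kappa(\tau,x)=\pl_\tau\int_0^\tau I_0\big(\kappa\sqrt{\tau^2-t^2}\big)\,u(t,x)\,dt,\]
where $I_0$ is the modified Bessel function. This classical transmutation sends $\cos(\omega t)$ to $\cos(\tau\sqrt{\omega^2-\kappa^2})$. On even functions it therefore turns $\pl_t^2$ into $\pl_\tau^2-\kappa^2$, and it commutes with $\Delta_g$. So
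\[(L+\kappa^2)u_\kappa=0,\qquad u_\kappa(0,\cdot)=u(0,\cdot),\qquad\pl_\tau u_\kappa(0,\cdot)=0.\]
The difference $u_\kappa-u$ is given by a Volterra kernel. This kernel and its $\tau$ derivative are $O(r^2e^{\kappa\sigma})$, since $\tau\leq r$. By Lemma \ref{sup1}, $r^j(|u_\kappa|+|\pl u_\kappa|)$ is square integrable on the domain of $u_\kappa$ for every $j$.

We now start the new wave at time $a'$, so that its domain is bounded by the light cone $\{r=t\}$. Let
\[\Omega=\{a'\leq t\leq r\},\qquad\varphi=r^2-t^2,\qquad v(t,x)=\varphi\,u_\kappa(t-a',x).\]
We use \eqref{div} and \eqref{conj} with $\psi=r^2$, $\gamma=1$, $c=2$ and $F=\log\varphi$. Here $N=4\varphi$ exactly, so $q=4/\varphi$ and $2q+\frac12Yq=0$. With $V=E_0+\kappa^2+q$ we have $\Box v+Vv=2\varphi^{-1}\mc Av$, and therefore
\[\dv\bj=\frac2\varphi(\mc Av)^2+(\nabla^2r^2-2g)(\nabla v,\nabla v)+\Big(2\kappa^2+2E_0-\frac14\Delta_g^2r^2\Big)v^2.\]
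By (H1) this is nonnegative as soon as $\kappa$ is large.

The current $\bj$ is smooth on $\Omega$, and it is integrable by the decay of $u_\kappa$. Its flux through the light cone is zero. Indeed
\[d\varphi(\bj)=\mc Av\,Yv-\tfrac12\big(\bg(\bD v,\bD v)-Vv^2\big)N-\tfrac12v^2Yb,\]
and $v$, $Yv$ and $N$ are all $O(\varphi)$. The divergence theorem, with a cutoff $\chi(r/R)$ and $R\to\infty$, gives
\[\int_{t=a',\ r>a'}dt(\bj)\leq0.\]
At $t=a'$, the function $v$ and its first derivatives do not depend on $\kappa$. So by \eqref{current}, $dt(\bj)$ is the sum of $a'\kappa^2v^2$ and of terms independent of $\kappa$. These terms are integrable, since $u(0,\cdot)$ and $\nabla u(0,\cdot)$ decay exponentially in $L^2$ by the hypothesis with $j=0,1$. We conclude that
\[\kappa^2\int_{r>a'}(r^2-a'^2)^2\,u(0,\cdot)^2\leq C,\]
with $C$ independent of $\kappa$. Letting $\kappa\to\infty$ ends the proof.
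\end{proof}

\section{The Inverse Problem}\label{inv}

We first prove Theorem \ref{general}. By Proposition \ref{stable2} and Lemma \ref{allE}, $X_2$ is admissible and $U=W_+=W_-$. The roles of $X_1$ and $X_2$ are symmetric, with $U^*$ in place of $U$. Let $(e_k^j)_k$ be an orthonormal basis of the range of $\Pi_j$. We take $a_0$ so large that Theorem \ref{support} holds on both manifolds, the cutoff in $\mc J$ is $1$ for $r\geq a_0$, and there are functions $b_k^j\in C_0^\infty(\{r<a_0\})$ with $\cjg b_k^j,e_l^j\cjd=\delta_{kl}$.

\begin{lem}\label{triang}
Let $a\geq a_0$. If $f\in L^2(X_1)$ is supported in $\{r\leq a\}$, then
\[Uf=\sum_k\cjg f,e_k^1\cjd\,Ub_k^1\quad\text{in }\{r>a\}.\]
The analogous formula holds for $U^*$.
\end{lem}
\begin{proof}
We may assume that $f$ is smooth. After subtracting $\sum\cjg f,e_k^1\cjd b_k^1$, we may assume that $f\in\mc H_1$. By finite speed of propagation, $\cos(t\sqrt{P_1})f=0$ in $\mc C_a$. So in $\mc C_a$,
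\[\cos(t\sqrt{P_2})Uf=\tfrac12\big(w_f(t)+w_f(-t)\big).\]
We have $\theta\geq1/(2r)$ in $\mc C_a$, and $\pl_t^jw_f=w_{f_j}$ with $f_j=(-i\sqrt{P_1})^jf$. Proposition \ref{close} thus gives the decay required in Theorem \ref{support}. Hence $Uf=0$ in $\{r>a\}$.
\end{proof}

Let $\mc O=\{r>a_0\}$. Using half-densities, we identify $L^2(\mc O)$ for both metrics with $L^2((a_0,\infty);L^2(M))$. Then $\mc J$ is the identity and
\[\Delta_j=-\pl_r^2+A_j(r),\]
where $A_j(r)$ is a symmetric second order differential operator on $M$ with principal symbol $h_j(r)^{-1}$.

\begin{prop}\label{h1h2}
We have $h_1(r)=h_2(r)$ for $r>a_0$.
\end{prop}
\begin{proof}
Let $\mc T$ be the Hilbert--Schmidt operator on $L^2(\mc O)$ whose kernel at $(x,x')$ is
\[\sum_kUb_k^1(x)\,\overline{e_k^1(x')}\ \text{ if }r>r',\qquad\sum_le_l^2(x)\,\overline{U^*b_l^2(x')}\ \text{ if }r<r'.\]
Both expressions are smooth on $\mc O\x\mc O$. By Lemma \ref{triang}, $\indic_{\mc O}U\indic_{\mc O}-\mc T$ commutes with $\indic_{\{r<a\}}$ for all $a$. It is therefore given by a bounded measurable family $U(r)$ of operators on $L^2(M)$.

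We next use $\Delta_2U=U\Delta_1$. Pair the kernel of $U$ with two smooth half-densities $\vartheta,\vartheta'$ on $M$. The result is $m(r)\delta(r-r')+k(r,r')$, where $m(r)=\cjg U(r)\vartheta,\vartheta'\cjd$ and $k$ is smooth on each side of the diagonal, with jump $[k]$. In the variables $p=(r+r')/2$ and $y=r-r'$ we have $\pl_r^2-\pl_{r'}^2=2\pl_p\pl_y$. Modulo locally bounded functions, the intertwining relation becomes
\[2m'(p)\delta'(y)+2[k]'(p)\delta(y)=\big\cjg\big(A_2(p)U(p)-U(p)A_1(p)\big)\vartheta,\vartheta'\big\cjd\,\delta(y).\]
Hence $m'=0$, so $U(r)=U_0$ is constant. Furthermore $A_2(r)U_0-U_0A_1(r)$ has a smooth kernel on $M\x M$.

We claim that $U_0$ is the identity. Let $f_T=\zeta(r-T)\vartheta$, with $\zeta\in C_0^\infty(0,1)$ nonzero. As a function on $X_1$, $f_T$ is the product of $\zeta(r-T)$, a fixed function on $M$ and $\exp(-\frac12\int_{a_0}^r\mu_1)$. The metric $h_1(r)$ increases with $r$ and $\nabla\mu_1$ is polynomially bounded, so $\|f_T\|_{H^1}\leq CT^C$. Taking the trace at $t=0$ in Proposition \ref{close} gives
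\[\|(U-\mc J)f\|_{L^2(T<r<T+1)}\leq CTe^{-\delta T}\|(1+\Delta_1)f\|,\qquad f\in\mc H_1\cap H^2.\]
We apply this to $\indic_{(E_0,\Lambda]}(\Delta_1)f_T$ with $\Lambda=e^{\delta T/2}$. The part of $f_T$ with energy above $\Lambda$ has norm $O(T^C\Lambda^{-1/2})$. Since $f_T\to0$ weakly, $\Pi_1f_T$ and $\mc Tf_T$ tend to zero in norm. It follows that $\|\zeta\|\,\|U_0\vartheta-\vartheta\|\to0$ as $T\to\infty$, which is the claim.

So the differential operator $A_2(r)-A_1(r)$ has a smooth kernel, and it must vanish.
\end{proof}

\begin{lem}\label{green}
For $z<0$, the kernels of $R_1(z)$ and $R_2(z)$ agree on $\mc O\x\mc O$.
\end{lem}
\begin{proof}
Now $B=0$ on $\mc O$. If $f\in\mc D_1$, then $w_f(t)+w_f(-t)$ solves the homogeneous wave equation in $\rr\x\mc O$. By Proposition \ref{close} and Theorem \ref{support} it vanishes at $t=0$, that is $Uf=f$ on $\mc O$. Thus $\indic_{\mc O}U=\indic_{\mc O}(1-\Pi_1)$, and for bounded $F$,
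\[\indic_{\mc O}F(\Delta_2)(1-\Pi_2)\indic_{\mc O}=\indic_{\mc O}UF(\Delta_1)U^*\indic_{\mc O}=\indic_{\mc O}F(\Delta_1)(1-\Pi_1)\indic_{\mc O}.\]
So for $f,f'\in C_0^\infty(\mc O)$, the two spectral measures of the pair $(f,f')$ differ by a measure with finite support. All moments of this difference are zero, because $\Delta_1^kf=\Delta_2^kf$ for every $k$. Hence the spectral measures are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $a>a_0$ and let $\Gamma=\{r=a\}$. For $z<0$, let $\Lambda_j(z)$ be the Dirichlet-to-Neumann map of $\Delta_j-z$ on $\{r\leq a\}\subset X_j$, and $\Lambda(z)$ that of the common exterior. The restriction of the kernel of $R_j(z)$ to $\Gamma\x\Gamma$ is the inverse of $\Lambda_j(z)+\Lambda(z)$. So $\Lambda_1(z)=\Lambda_2(z)$ by Lemma \ref{green}.

We now use the theorem of Belishev and Kurylev \cite{BK,KKL}, in the form given in \cite{KKLM}. It says that two compact connected manifolds with the same boundary and boundary metric, whose maps $\Lambda_j(z)$ agree for all $z<0$, are related by an isometry fixing the boundary. This isometry preserves boundary normal coordinates, so it is the identity near $\Gamma$. We extend it by the identity on $\{r>a\}$.
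\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Xi_j$ be the diffeomorphism which Proposition \ref{normal} below associates to $g_j$. Using it to identify the ends, we make $g_j$ exponentially close to $g_0$, in product form. This changes $\mc J$ by an operator which is bounded from $e^{\eta r}H^1$ to $L^2$ for small $\eta$. By \eqref{decay}, the wave operators $W_\pm(X_j,X_0)$ are not affected. Section \ref{scat} shows that they exist and are complete, and that $X_j$ is admissible. By the chain rule,
\[S_2=W_+(X_1,X_0)^*\,W_+(X_2,X_1)^*W_-(X_2,X_1)\,W_-(X_1,X_0).\]
So the hypothesis means that $W_+(X_2,X_1)=W_-(X_2,X_1)$ on the range of $\indic_I(\Delta_1)$. Theorem \ref{general} gives an isometry, which is equal to $\Xi_2^{-1}\circ\Xi_1$ near infinity.
\end{proof}

\textsl{Remark}: Two ACH metrics with the same pseudohermitian structure at infinity are exponentially close. Suppose that their scattering matrices in the sense of \cite{GSB} agree at the energy $E$. By \cite[Section 5]{GSB}, $D_1(E)f_0$ is the Poisson transform on $X_1$ of a smooth boundary function. The Poisson transform of that function on $X_2$ has the same two leading terms, so it differs from $\mc JD_1(E)f_0$ by some $w\in e^{-\eta r}H^2$. Then $BD_1(E)f_0=-(\Delta_2-E)w$, and the density in \eqref{density} vanishes at $E$. This is how Theorem \ref{general} gives Theorem 1.4 of \cite{GSB}.

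\section{Appendix}

We construct the product decomposition used in the proof of Theorem \ref{main}. All norms and covariant derivatives are those of $g_0$.

\begin{prop}\label{normal}
Let $g$ satisfy \eqref{asym}. There are $\eps'>0$ and a diffeomorphism $\Xi$ between neighborhoods of infinity in $X_0$ such that $\Xi_*g=dr^2+h(r)$. In normal coordinates, $\Xi$ differs from the identity by $O(e^{-\eps'r})$ with all derivatives.
\end{prop}
\begin{proof}
For a tensor $\tau$ we put $|\tau|_k=\max_{|I|=k}|\mc L^I\tau|$, which is a function on $X_0$. We claim that
\begin{equation}\label{killing}
|\nabla^k\tau|\leq C_k\sum_{j\leq k}|\tau|_j,\qquad|du|\leq C|u|_1\ \text{ for functions }u.
\end{equation}
Let $x=\exp(Z)o$ with $Z\in\mf p$, and let $(e_i)$ be an orthonormal basis of $\mf p$. The Killing fields $\cosh(\ad Z)^{-1}e_i$ are bounded in $\mf g$. Translating $x$ to $o$ turns them into $e_i-\tanh(\ad Z)e_i$. These are also bounded in $\mf g$, and they are orthonormal at $o$. This proves \eqref{killing}. Below we allow $\eps$ to decrease finitely many times.

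We first solve the eikonal equation $|d\tilde r|_g=1$ with $\tilde r=r+\phi$. With $\gamma=g^{-1}-g_0^{-1}$, it reads
\[2\cjg dr,d\phi\cjd+|d\phi|^2+\gamma(d\tilde r,d\tilde r)=0.\]
Replace $\gamma$ by $\chi(r-T)\gamma$, for which \eqref{asym} holds uniformly in $T$, and solve inwards by characteristics, with $\phi=0$ near infinity. Let $\nu$ be the gradient of $\tilde r$ for the cut off metric. Apply $\mc L^I$ with $|I|=k\geq1$, and use \eqref{killing} and Lemma \ref{dist}. As long as $|\phi|_1+|\phi|_2\leq1/r$, we get
\[|\nu\mc L^I\phi|\leq\frac Cr|\phi|_k+Cr^C\big(e^{-\eps r}+M_k+M_k^2\big),\qquad M_k=\sum_{1\leq j<k}|\phi|_j.\]
The factor $C/r$ in the term of top order comes from the bound on $\nabla Zr$. Since $\nu r\geq\frac12$ for large $r$, Gronwall's inequality from infinity and induction on $k$ give $|\phi|_k\leq C_kr^{C_k}e^{-\eps r}$. In a region $\{r\geq r_1\}$ independent of $T$, this improves the assumption on $|\phi|_1+|\phi|_2$. It also bounds $\nabla^2\phi$, so the solution exists in that whole region. Integration in $r$ bounds $\phi$ itself. Letting $T\to\infty$ along a sequence, we obtain a solution $\tilde r$ for $g$ such that $\phi$ and $\xi=\nu-\pl_r$ are $O(e^{-\eps r})$, together with all their derivatives $\mc L^I$.

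Next let $F_t$ and $\tilde F_t$ be the flows of $\pl_r$ and $\nu$, and let $\xi_t=F_t^*\xi$ for $t\geq0$. Then $(\pl_t-\mc L_{\pl_r})\xi_t=0$. Since $[Z,\pl_r]=\nabla Zr$ for $Z\in\mf g$, we have as above
\[|(\pl_t-\mc L_{\pl_r})\mc L^I\xi_t|\leq\frac Cr|\xi_t|_k+Cr^C\sum_{j<k}|\xi_t|_j,\qquad|I|=k\geq1.\]
By the convexity of $r$, $F_t^*$ does not increase the length of vectors. Gronwall's inequality therefore gives $|\xi_t|_k\leq C_k(r+t)^{C_k}e^{-\eps(r+t)}$, and by \eqref{killing} the covariant derivatives of $\xi_t$ obey bounds of the same form.

The maps $\Xi_t=F_{-t}\circ\tilde F_t$ satisfy $\pl_t\Xi_t=\xi_t\circ\Xi_t$. Hence they converge as $t\to\infty$ to a map $\Xi$ with the stated estimates, and $\Xi$ is a diffeomorphism near infinity. Passing to the limit, we find $\Xi\circ\tilde F_t=F_t\circ\Xi$ and $r\circ\Xi=\tilde r$. So for the metric $\Xi_*g$, the gradient of $r$ is $\pl_r$ and has length one. This means that $\Xi_*g=dr^2+h(r)$.
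\end{proof}

\end{document}
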